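\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\E}{\mathbf{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathsf{Q}}

\begin{document}

\title{Crystallization and Poisson statistics for non-Hermitian random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the local eigenvalue statistics of periodic $N\times N$ Gaussian non-Hermitian block band matrices with a general finite range variance profile, when the bandwidth satisfies $W\to\infty$ and $W\log N\ll\sqrt N$. If the profile has no drift, the statistics are Poisson. Any nonzero drift splits the spectrum into two coexisting phases. An explicit positive proportion of the eigenvalues condenses on concentric circles at distance of order $1/W$ from each other, and is locally equally spaced along them. Between the circles the eigenvalues form a Poisson process whose intensity is strictly below that of the circular law.
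\end{abstract}

\section{Introduction}\label{s:1}
Fix integers $R_\pm\ge0$ with $R=R_-+R_+\ge1$, and numbers $s_j>0$, $-R_-\le j\le R_+$, with sum one. We study $N\times N$ matrices $H$, $N=WL$, composed of $W\times W$ blocks $H_{xy}$, $x,y\in\mathbb Z/L\mathbb Z$. The entries of the blocks $H_{x,x+j}$ are independent centered circular complex Gaussian variables of variance $s_j/W$, and all other blocks vanish. We call $W$ the \emph{bandwidth}, and
\[
b=\sum_j js_j,\qquad d=\sum_j(j-b)^2s_j
\]
the \emph{drift} and the \emph{variance} of the profile.

Hermitian band matrices pass from random matrix statistics to Poisson statistics at $W\sim\sqrt N$. This was predicted in \cite{FM}; for proofs see \cite{YY}, \cite{Dr}, \cite{FZ} and the references there. M.~and T.~Shcherbina \cite{SS1}, \cite{SS2} located the same threshold for characteristic polynomials of non-Hermitian band matrices, as a step towards an Anderson transition for their eigenvalues. For the profile $s_{-1}=s_0=s_1=1/3$ the transition was then proved by Han \cite{H2}. He obtained Ginibre statistics for $W\gg\sqrt N$, a critical process for $W\sim\sqrt N$, and Poisson statistics of intensity $1/\pi$ for $1\ll W\ll\sqrt N/\log^{3/2}N$. On the global scale, the circular law holds as soon as $W\to\infty$ \cite{H1}, \cite{HS}.

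These local results concern symmetric profiles. Symmetry is forced in the Hermitian case, whereas a non-Hermitian profile generically has $b\ne0$. We show that the narrow band phase is then not the Poisson phase, and we identify it. Throughout we assume
\begin{equation}\label{regime}
W\to\infty,\qquad W^2\log^2N/N\to0 .
\end{equation}
The growth of $W$ may be arbitrarily slow. Let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $H$, and for $0<\rho<1$ set
\[
\omega(z)=Wb(1-|z|^2),\qquad \sigma(\rho)=(1-\rho)d+\rho b^2,\qquad
p(\rho)=\frac{\rho b^2}{\sigma(\rho)},\qquad \kappa(\rho)=\frac{\rho|b|}{\sigma(\rho)} .
\]
Our two theorems describe the spectrum away from, and near, the circles on which $\omega$ is a half-integer.

\begin{theorem}\label{t:P}
Assume (\ref{regime}). Let $|z_N|^2\to\rho\in(0,1)$ and $\liminf\mathrm{dist}(\omega(z_N),\mathbb Z+\frac12)>0$. Then $\sum_j\delta_{\sqrt N(\lambda_j-z_N)}$ converges in law to the Poisson process on $\mathbb C$ of intensity $(1-p(\rho))/\pi$.
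\end{theorem}

\begin{theorem}\label{t:C}
Assume (\ref{regime}) and $b\ne0$. Let $\nu_N\in\mathbb Z+\frac12$ and $1-\nu_N/(Wb)\to\rho\in(0,1)$. Let $\mathcal E_N$ be the set of eigenvalues with $|\omega(\lambda)-\nu_N|\le\varepsilon_N$, where $\varepsilon_N\to0$ slowly enough. Then $|\mathcal E_N|/L\to\kappa(\rho)$ in $L^1$. If $\lambda$ is chosen uniformly from $\mathcal E_N$, then
\begin{equation}\label{lattice}
\sum_{j=1}^N\delta_{L(\lambda_j/\lambda-1)}\ \longrightarrow\ \sum_{k\in\mathbb Z}\delta_{2\pi ik/\kappa(\rho)}
\end{equation}
vaguely in probability.
\end{theorem}

Consecutive circles differ by $1/(W|b|)$ in $|z|^2$, so they contribute $Np/\pi$ to the coarse-grained density. The Poisson phase contributes $N(1-p)/\pi$, and the circular law sees only the sum. For example, if $s_0=s_1=1/2$, then $p(\rho)=\rho$ and half of all eigenvalues crystallize. For every $b\neq 0$ the local circular law fails on the scale $1/W$. The lattice spacing $W/N$, the Poisson spacing $N^{-1/2}$ and the distance $1/W$ between circles merge at $W\sim\sqrt N$, so (\ref{regime}) is the natural range up to the logarithm.

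For $b=0$ the condition on $\omega$ is void. Theorem \ref{t:P} then extends the Poisson limit of \cite{H2}, for growing $W$ and away from the origin, to all these profiles and to a larger range of $W$. We do not treat the origin, the edge, non-Gaussian entries, or the remaining logarithmic window.

Eigenvalue curves caused by a drift go back to Hatano and Nelson \cite{HN}. For scalar tridiagonal matrices with real potential, Goldsheid and Khoruzhenko \cite{GK} proved regular spacing along them. Curves surrounded by localized eigenvalues have been seen in models with one or two channels \cite{ML}, \cite{HuN}. The role of half-integers agrees with the sigma model prediction of \cite{ABK} for chiral wires.

The main idea is to expand $\det(H-z)$ according to the winding number $m$ of a permutation around the ring. The $m$th term is close to a ratio $c_m(z)$ of determinants of \emph{open} chains, in which $m$ boundary conditions have been moved from one end to the other. We prove that
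\[
\pm\det(H-z)\approx c_m(z)\ \text{ if }|\omega(z)-m|<\tfrac12,\qquad
\pm\det(H-z)\approx c_m(z)+c_{m+1}(z)\ \text{ if }\omega(z)\approx m+\tfrac12 .
\]
The zeros of $c_m$ give the Poisson process, and the solutions of $c_{m+1}/c_m=-1$ give the lattice. All the estimates on open chains come from one transfer operator.

The use of a transfer operator is modelled on \cite{SS1}. The Kac--Rice formula for eigenpairs was used in \cite{Fy} and \cite{H2}. For the symmetric model, \cite{H2} also contains a positive expansion of the Jacobian, the study of the null vector of a chain with a deleted row, and a use of Jensen's formula to exclude close pairs. Our factorization is a form of the avalanche principle of \cite{GS}.

Section \ref{s:2} introduces the open chains and their integral representation. Section \ref{s:3} analyses the transfer operator. In Section \ref{s:4} we factorize $\det(H-z)$, and in Section \ref{s:5} we prove the theorems. Two lemmas are proved in the Appendix. The letters $c,C$ stand for positive constants which do not depend on $W$, $N$ or the length of a chain, and $W$ is always large.

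\section{Integral representation}\label{s:2}
A \emph{chain} of length $\ell\ge4R$ is a matrix $M(z)$ with column blocks $y=1-R_-,\dots,\ell+R_+$ and rows of two kinds. The \emph{bulk} block rows $x=1,\dots,\ell$ are distributed as consecutive block rows of $H-z$, with $\mathbb Z/L\mathbb Z$ replaced by $\mathbb Z$. Put $O_x=\{x+1-R_-,\dots,x+R_+\}$. For $y\in O_0$ (left) and $y\in O_\ell$ (right) there are also $k_y$ \emph{boundary} rows. They are supported on the block $y$ and have independent centered complex Gaussian entries of variance $1/W$. We require
\[
\sum_{y\in O_0}k_y=WR_-+m,\qquad\sum_{y\in O_\ell}k_y=WR_+-m,
\]
and call $m$ the \emph{flux}. The matrix is square, and we write $D(z)=\det M(z)$. Set
\[
\rho=|z|^2,\qquad\tilde s_j=(1-\rho)s_j+\rho\,\delta_{j0},\qquad k_y^*=W\sum_{x\notin[1,\ell]}\tilde s_{y-x},\qquad \delta=m-\omega(z).
\]
Outside $O_0\cup O_\ell$ we have $k_y^*=0$ and put $k_y=0$. The chain is \emph{admissible} at $z$ if
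\[
\min(\rho,1-\rho)\ge C_0^{-1},\qquad |k_y-k_y^*|\le C_0 .
\]
Here $C_0$ is any fixed number, and all estimates are uniform over admissible chains. Since
\begin{equation}\label{delta}
\sum_{y\in O_0}(k_y-k_y^*)=\delta=\sum_{y\in O_\ell}(k_y^*-k_y),
\end{equation}
the number $\delta$ is bounded.

\begin{lemma}\label{l:gen}
Let the chain be admissible at $z$.

(a) Almost surely, for all $z'$, no null vector of $M(z')$, or of $M(z')$ with one row deleted, has a vanishing block.

(b) $\E\log^2|D(z)|\le(W\ell)^C$ and $\E\log^2|\det(H-z)|\le N^C$.
\end{lemma}
The proof is in the Appendix.

For a real vector $t=(t_y)$, defined up to an additive constant, put $g_y=t_{y+1}-t_y$ and
\begin{align*}
\Sigma_x&=\sum_js_je^{t_{x+j}},\qquad\Lambda_x=\log\Sigma_x-t_x,\qquad l_x(\chi)=\sum_js_je^{t_{x+j}/2}\chi_{x+j},\\
\Phi_x&=\rho\,(e^{-\Lambda_x}-1+\Lambda_x)+(1-\rho)\Big(\Lambda_x-\sum_js_j(t_{x+j}-t_x)\Big).
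\end{align*}
For $w\in\mathbb C$ define Hermitian forms of $\chi\in\mathbb C^{\ell+R}$ by
\[
C_x=\sum_js_j|\chi_{x+j}|^2-\frac{|l_x(\chi)|^2}{\Sigma_x},\qquad
B_x=\Big|\frac{ze^{t_x/2}\,l_x(\chi)}{\Sigma_x}-(z+w)\chi_x\Big|^2 .
\]
Attach to each bulk block row nonnegative integers $q_x,n_{xj},i_x$ and $r_x\in\{0,1\}$, subject to
\begin{equation}\label{constr}
q_x+\sum_jn_{xj}+i_x+r_x=W,\qquad q_y+\sum_jn_{y-j,j}+k_y=W-1
\end{equation}
for all $x$ and $y$. Variables of rows outside $[1,\ell]$ are zero. Set
\begin{align}
P_x&=e^{-W\rho}\frac{(W\rho)^{q_x}}{q_x!}\,e^{\tau(q_x-W\rho)}\,\frac{(W-q_x-r_x)!}{W^{i_x}}\prod_j\frac{s_j^{n_{xj}}}{n_{xj}!},\notag\\
S&=\sum_{(\ref{constr})}\ \prod_xP_x\cdot\Big[\prod_xX_x^{i_x}\tilde X_x^{r_x}\Big]\det\sum_x\big(X_xC_x+\tilde X_xB_x\big),\label{S}\\
I(w,\tau)&=\int S\,d\mu,\qquad d\mu=\exp\Big\{-W\sum_x\Phi_x+\sum_y(k_y^*-k_y)t_y\Big\}dg .\notag
\end{align}
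Square brackets denote the extraction of a coefficient.

Let $a$ be a boundary row on the block $y$. Define $S_a$ as $S$ with three changes: $w=\tau=0$, the number $k_y$ is replaced by $k_y-1$ in (\ref{constr}), and the $y$th row and column are deleted from the determinant. Put $I_a(F)=\int F(t)S_a\,d\mu$. Let $\psi^a$ be the null vector of $M(z)$ without the row $a$, and let $t^a_y=\log\|\psi^a_y\|^2$ be the logarithms of its block masses.

\begin{proposition}\label{p:IR}
The number $I_a(1)>0$ does not depend on $a$, and
\begin{equation}\label{null}
\E F(t^a)=I_a(F)/I_a(1).
\end{equation}
The zeros $\lambda$ of $D$ are almost surely simple. The measure $\E\sum_\lambda|D(\lambda+w)/D'(\lambda)|^2\delta_\lambda$ has density at most
\begin{equation}\label{Z}
Z(z,w)=\frac W\pi\,e^{W\rho\ell\tau}\,\frac{I(w,\tau)}{I_a(1)},\qquad\tau=\log|1+w/z|^2,
\end{equation}
and the mean density of zeros is $\varrho(z)=\lim_{w\to0}Z(z,w)/|w|^2$.
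\end{proposition}

\begin{proof}
We use the Kac--Rice theorem \cite[Chapter 6]{AW} in the following form. Let $G$ be a holomorphic Gaussian field from a domain in $\mathbb C^k$ to $\mathbb C^{k'}$ with nondegenerate one-point laws. If $k'>k$, it almost surely has no zeros. If $k'=k$, its zeros are almost surely nondegenerate, and the mean sum of nonnegative weights $F$ over them is
\[
\int p_{G(u)}(0)\,\E\{F\,|\det G'(u)|^2\mid G(u)=0\}\,du ,
\]
where $p_{G(u)}$ is the density of $G(u)$.

Apply this to $(z,v)\mapsto M(z)v$ in an affine chart of the projective space. By Lemma \ref{l:gen} we may assume that all blocks of $v$ are nonzero. At a zero the Jacobian determinant is $\pm D'(z)$, so the zeros of $D$ are simple. The law of the chain is invariant under unitary changes of basis in the blocks. Hence we may take $v=v(t)$, whose $y$th block is $(e^{t_y/2},0,\dots,0)$, with the volume element $e^{W\sum t_y}dg$ up to a constant. The density of $M(z)v(t)$ at zero is
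\[
\prod_x\Big(\frac W{\pi\Sigma_x}\Big)^We^{-W\rho e^{t_x}/\Sigma_x}\prod_y\Big(\frac W{\pi e^{t_y}}\Big)^{k_y}.
\]
Its product with the volume element is $c_*\,d\mu$, where $c_*$ does not depend on $t$. Let $\E_t$ be the expectation given $M(z)v(t)=0$. Then $\varrho(z)=c_*\int\E_t|D'(z)|^2d\mu$, and the weighted density is at most $c_*\int\E_t|D(z+w)|^2d\mu$.

Now fix $z$ and apply the theorem to the rows other than $a$. Call the first column of each block \emph{special}, and let $D_a$ be the determinant of $M(z)$ with the row $a$ replaced by the unit vector of the special column of its block $y$. With the normalization $t_y=0$, the Jacobian determinant is $\pm D_a$, and the density lacks one factor $W/\pi$. Therefore
\begin{equation}\label{norm}
c_*\int F(t)\,\E_t|D_a|^2d\mu=\frac W\pi\,\E F(t^a).
\end{equation}

It remains to compute the conditional expectations. The rows remain independent under $\E_t$. For independent rows $M_k$, the quantity $\E|\det M|^2$ is the coefficient of $\prod u_k$ in $\det\sum_ku_k\E M_k^*M_k$. Let $U_x$ be the sum of the $u_k$ over the bulk block row $x$, and $U_y^\partial$ the sum over the boundary rows on $y$. By Gaussian regression, for $M(z+w)$ the matrix $\sum u_k\E_tM_k^*M_k$ is a direct sum. On the special columns it is $\sum_x(U_xC_x/W+u_{x,1}B_x)$. On the other columns it is diagonal, with the entry
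\[
W^{-1}\Big(\sum_js_jU_{y-j}+U_y^\partial\Big)+\rho e^\tau u_{y,k}
\]
at the $k$th column of the block $y$. The last term is present only for $1\le y\le\ell$.

Expand the product of these entries. Let $q_y$ columns of the block $y$ choose the last term, and let $n_{y-j,j}$ choose $U_{y-j}$. Exactly $k_y$ must choose $U_y^\partial$. There are $(W-1)!/(q_y!\,k_y!\prod_jn_{y-j,j}!)$ such choices. The multilinear coefficients of $U_x^{W-q_x-r_x}$ and $(U_y^\partial)^{k_y}$ are $(W-q_x-r_x)!$ and $k_y!$. This gives
\[
\E_t|D(z+w)|^2=c_{**}\,W^{\sum(i_x+r_x)-\sum k_y}\,e^{W\rho\ell\tau}S,\qquad\sum_x(i_x+r_x)=\ell+R,
\]
with $c_{**}$ depending only on $W,\ell,\rho$. For $D_a$ the same calculation gives $S_a$. Both sums in the exponent of $W$ then drop by one, so the prefactor is unchanged. Together with (\ref{norm}) this proves all the claims.
\end{proof}

\section{Analysis of the transfer operator}\label{s:3}
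For a Hermitian form $A$, let $\hat A$ be obtained by replacing $\chi_y\bar\chi_{y'}$ with the product $\theta_y\bar\theta_{y'}$ of Grassmann generators. Then $\det A$ is the coefficient of $\prod\theta_y\bar\theta_y$ in $e^{\hat A}$. Hence the coefficient in (\ref{S}) is the top coefficient of $\prod_x\hat C_x^{i_x}\hat B_x^{r_x}/i_x!$. In $S_a$ there is an extra factor $\theta_y\bar\theta_y$.

Add the block rows one at a time. After row $x$, no further row meets the blocks to the left of $O_x$. For those blocks we integrate over $g_y$, impose (\ref{constr}), and extract the coefficient of $\theta_y\bar\theta_y$. The remaining state consists of
\begin{itemize}
\item the $R-1$ gradients $g_y$ inside $O_x$;
\item the contributions $n_y$, $y\in O_x$, already made to the column sums in (\ref{constr});
\item a monomial of bidegree $(k,k)$ in $\theta_y,\bar\theta_y$, $y\in O_x$.
\end{itemize}
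The sum $\sum n_y+k=WR_-+m$ is conserved, so only $R-1$ of the $n_y$ are free. We use the variables
\[
\xi_y=\sqrt W g_y,\qquad \eta_y=W^{-1/2}\Big(n_y-W\sum_{x'\le x}\tilde s_{y-x'}\Big),
\]
where $x'$ runs over $\mathbb Z$, and extend functions of $\eta$ as constants on lattice cells. The state space becomes $L^2(\mathbb R^{R-1})\otimes L^2(\mathbb R^{R-1})\otimes\mathbb V$ with $\dim\mathbb V<\infty$.

We allow the weight $F=e^{s(t_{y'}-t_y)}$ with $y\in O_0$, $y'\in O_\ell$. By (\ref{delta}), the linear part of the exponent is then $(\delta+s)\sum g_y$, plus terms involving only gradients inside $O_0$ and $O_\ell$. Let $\K=\K(w,\tau,s)$ be $W^R$ times the operator which adds $R$ rows. It depends on the boundary rows only through $m$. Up to a common power of $W$, both $I$ and $I_a$ have the form
\begin{equation}\label{transfer}
(\Psi_1,\K^n\Psi_0),\qquad n=\lfloor\ell/R\rfloor-2 .
\end{equation}
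Here the pairing is bilinear, $\Psi_0$ contains the left boundary and the first $R$ rows, and $\Psi_1$ contains the remaining rows and the right boundary.

As generators at the cut $x$ we choose
\[
\vartheta_y=e^{-g_y/2}\theta_{y+1}-\theta_y\quad(y,y+1\in O_x),\qquad\theta_*=\theta_{x+R_+},
\]
and their conjugates. The \emph{level} $\alpha\in\{0,1,2\}$ of a monomial is the number of factors $\theta_*,\bar\theta_*$ in it. We write $\K_{\alpha'\alpha}$ for the block of $\K$ leading from level $\alpha$ to level $\alpha'$.

At $w=0$ the forms $C_x,B_x$ vanish on $\chi=(e^{t_y/2})$, so they involve only the $\vartheta$'s. Moving the cut replaces $\theta_*$ by $e^{-g/2}\theta_*-\vartheta$. Extracting the leftmost $\theta\bar\theta$ is the same as extracting the leftmost $\vartheta\bar\vartheta$. Thus only a factor $w$ can create $\theta_*$, and only $\bar w$ can create $\bar\theta_*$. In particular,
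\begin{equation}\label{rule}
\text{a term of degree $k$ in $(w,\bar w)$ raises the level by at most $k$.}
\end{equation}
The empty monomial has level $0$, and the top monomial has level $2$.

Let $Q_x(w)$ be the form $(1-\rho)C_x+B_x$ at $t=0$. Let $\mathcal G(w)$ be the map on $\mathbb V$ which adds one row with the weight $e^{\hat Q_x(w)}$ at $t=0$.

\begin{lemma}\label{l:lim}
For complex $|w|\le1$, $|s|\le\sqrt W$, $|\tau|\le1/\sqrt W$,
\[
\K=\mathcal B(s/\sqrt W)\otimes\mathcal F(\sqrt W\tau)\otimes\mathcal G(w)^R+O(W^{-1/2})
\]
in the Hilbert--Schmidt norm. The families $\mathcal B,\mathcal F$ are analytic and independent of $W$. At zero they have centered nondegenerate Gaussian kernels, and changing the sign of the parameter amounts to reflecting the variables. After multiplication by powers of $W$, the vectors $\Psi_0,\Psi_1$ have product approximations with the same properties.
\end{lemma}

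\begin{proof}
The first term of $\Phi_x$ is nonnegative. The second is a convex function of the $R$ gradients of the row, with a nondegenerate minimum $0$ at the origin. So $W\Phi_x\ge c\min(|\xi|^2,\sqrt W|\xi|)$ in these variables. The Grassmann coefficients are smooth in $g$ and, with their derivatives, are $O(e^{C|g|})$. By Taylor's formula we may replace $\Phi_x$ by its quadratic part, drop $\delta$, and put $g=0$ in these coefficients. The error is $O(W^{-1/2}e^{-|\xi|})$. Integration over the gradient joining $O_x$ to $O_{x+R}$ gives $\mathcal B$.

At $\tau=0$, the weight $P_x$ is a Poisson probability times a multinomial probability times $\prod_{k<i_x}(W-q_x-r_x-k)/W$. Let $u$ be the deviation of $(q_x,n_{xj})$ from $(W\rho,W(1-\rho)s_j)$, divided by $\sqrt W$. Use Stirling's formula for $|u|\le W^{1/6}$ and Chernoff's bound otherwise. This gives
\[
W^{(R+1)/2}P_x=(1-\rho)^{i_x}\,\mathsf g(u)\,e^{\sqrt W\tau u_q}+O(W^{-1/2}e^{-c|u|^2}),
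\]
where $u_q$ is the $q$-coordinate and $\mathsf g$ is a centered nondegenerate Gaussian density in $R+1$ free coordinates.

The kernel of $\K$ is the sum of the product of $R$ such weights with $2R$ prescribed column sums. A unit can be moved between any two adjacent column blocks within a row. Hence all integer column sums with the correct total are attained, and the summation sets are translates of one lattice. We obtain a Riemann sum for a marginal of a Gaussian density, which defines $\mathcal F$. The bounded shifts caused by $i_x,r_x,k,\delta$ affect only the error term. Summation over $i_x,r_x$ with the factors $(1-\rho)^{i_x}$ produces $e^{\hat Q_x(w)}$. The vectors $\Psi_0,\Psi_1$ contain at least $R$ and fewer than $2R$ rows, and are treated in the same way.
\end{proof}

The last computation also applies to a whole chain of fixed length. It shows that, after division by a common factor, the finitely many weights in $S$ and $S_a$ converge, and
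\begin{equation}\label{fixed}
S\big|_{\tau=0}\to\det\sum_x\big((1-\rho)C_x+B_x\big),\qquad S_a\to\text{its $(y,y)$ minor at $w=0$}.
\end{equation}

Let $\Q=\Q_\ell$ be the matrix of the form
\[
\sum_xQ_x(0)=\sum_x\Big((1-\rho)\big(\langle|\chi|^2\rangle_x-|\langle\chi\rangle_x|^2\big)+\rho|\langle\chi\rangle_x-\chi_x|^2\Big),\qquad\langle\chi\rangle_x=\sum_js_j\chi_{x+j},
\]
in the variables $\chi_{y+1}-\chi_y$. It is banded, satisfies $c\le\Q\le C$, and away from its ends it is a Toeplitz matrix with row sums $\sigma=\sigma(\rho)$. The Neumann series for $\Q^{-1}$ therefore gives
\begin{equation}\label{Q}
|(\Q^{-1})_{yy'}|\le Ce^{-c|y-y'|},\qquad\|\Q^{-1}\mathbf 1-\sigma^{-1}\mathbf 1\|_{\ell^1}\le C .
\end{equation}

\begin{lemma}\label{l:spec}
Let $w=0$, $|s|\le c\sqrt W$, $|\tau|\le c/\sqrt W$. There are analytic functions $e_\alpha(\tau,s)$, $\alpha=0,2$, of modulus comparable to one, and bounded rank one projections $\Pi_\alpha$, such that
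\begin{equation}\label{powers}
\K_{\alpha\alpha}^n=e_\alpha^n\big(\Pi_\alpha+O(e^{-cn})\big),\qquad\|\K_{11}^n\|\le Ce^{-cn}|e_0|^n .
\end{equation}
Moreover, $e_0(0,0)=e_2(0,0)=:e_*>0$ and
\begin{equation}\label{taylor}
|\log(e_\alpha(\tau,s)/e_*)|\le C\big(|\tau|+W|\tau|^2+(|s|+|s|^2)/W\big).
\end{equation}
For $I_a(1)$, the expression (\ref{transfer}) equals $e_*^n(A_0+O(e^{-cn}))$ with $c\le A_0\le C$.
\end{lemma}

\begin{proof}
The diagonal blocks of $\mathcal G(0)$ act only on the $\vartheta$'s. We have $\mathcal G_{00}=\mathcal G_{22}$, acting on monomials with equally many $\vartheta$'s and $\bar\vartheta$'s. For $\mathcal G_{11}$ these numbers differ by one. An entry of $\mathcal G_{\alpha\alpha}^\ell$ is $\det\Q_\ell$ times a Gaussian Grassmann expectation $\langle\mathsf m\mathsf m'\rangle$ with covariance $\Q_\ell^{-1}$. Here $\mathsf m$ is the initial monomial and $\mathsf m'$ is the complement of the final one, so they sit at opposite ends. Wick's formula and (\ref{Q}) give
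\[
\langle\mathsf m\mathsf m'\rangle=\langle\mathsf m\rangle\langle\mathsf m'\rangle+O(e^{-c\ell}),
\]
and $\langle\mathsf m\rangle=0$ if $\alpha=1$.

Thus $\mathcal G_{00}^\ell/\det\Q_\ell$ is within $O(e^{-c\ell})$ of a bounded rank one matrix with an entry equal to $1$. Its norm is comparable to one, and the norm of its second exterior power is $O(e^{-c\ell})$. Hence $\mathcal G_{00}$ has a simple, strictly dominant eigenvalue whose $\ell$th power is comparable to $\det\Q_\ell$. The spectral radius of $\mathcal G_{11}$ is strictly smaller.

The operators $\mathcal B(0),\mathcal F(0)$ are compact with positive kernels. By Jentzsch's theorem each has a simple, strictly dominant eigenvalue with positive left and right eigenfunctions. Now (\ref{powers}) follows from Lemma \ref{l:lim} and analytic perturbation theory. The contour integral formulas also show that $e_\alpha$ and $(\K_{\alpha\alpha}/e_\alpha)^n$ differ from their Gaussian counterparts by $O(W^{-1/2})$, uniformly in $n$. The counterpart of $e_\alpha$ is even in $\sqrt W\tau$ and in $s/\sqrt W$. Cauchy's estimates then give (\ref{taylor}) with $e_\alpha(0,0)$ in place of $e_*$.

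By (\ref{rule}), only $\K_{00}$ contributes to $I_a$ when $a$ is a right row, and only $\K_{22}$ when $a$ is a left row. In both cases the Gaussian counterpart of (\ref{transfer}) is $\det\Q_\ell$ times two pairings of positive Gaussian functions. So $|(\Psi_1,\Pi_\alpha\Psi_0)|\ge c$. By Proposition \ref{p:IR}, the two versions of $I_a(1)$ are equal and positive for every $n$. This forces $e_0(0,0)=e_2(0,0)>0$ and proves the last assertion.
\end{proof}

\begin{lemma}\label{l:gamma}
The number $\gamma=R^{-1}\partial_s\log e_0(0,0)$ satisfies $W\sigma\gamma=\delta+\frac12+o(1)$ as $W\to\infty$.
\end{lemma}
This is the source of the half-integers in our theorems. The proof is in the Appendix.

\begin{proposition}\label{p:chain}
Let $W\to\infty$. The following hold uniformly for admissible chains with $\ell\ge W$.

(i) If $a$ is a right boundary row, $y\in O_0$, $y'\in O_\ell$ and $-1\le s\le1$, then
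\[
\E\exp\{s(t^a_{y'}-t^a_y-\ell\gamma)\}\le Ce^{Cs^2\ell/W},\qquad\gamma=\frac{\delta+\frac12+o(1)}{W\sigma}.
\]
For a left row the same holds with $\delta-\frac12$ in place of $\delta+\frac12$.

(ii) $\varrho(z)=\pi^{-1}W\ell\,(1-p(\rho)+o(1))$.

(iii) The number $\mathcal N$ of zeros of $D$ in a disc of radius $r\le1/(4\ell)$ centered at $z$ satisfies
\[
\E\{\mathcal N;\ \mathcal N\ge2\}\le CW\ell^3r^4 .
\]
\end{proposition}

\begin{proof}
(i) By (\ref{null}) and Lemma \ref{l:spec}, $\E e^{s(t^a_{y'}-t^a_y)}\le C|e_0(0,s)/e_*|^n$. Also $\log(e_0(0,s)/e_*)=Rs\gamma+O(s^2/W)$. This proves the bound for a right row. Deleting a left row gives the same matrix as deleting a right row from an admissible chain of flux $m-1$.

(ii) In $I(w,\tau)$ the level must pass from $0$ to $2$. So the lowest order term is a multiple of $w\bar w$, in which the level is raised twice and never lowered. Sum over the two places where it is raised, and use (\ref{powers}) with $e_0=e_2=e_*$. The time spent at level $1$ is exponentially damped, so at $\tau=0$ the sum is $e_*^n(nA_1+O(1))$, with $A_1$ bounded. By Proposition \ref{p:IR},
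\begin{equation}\label{affine}
\pi\varrho(z)/W=A_2\ell+O(1)
\end{equation}
for all $\ell\ge C$, where $A_2$ depends on $\ell$ only through its residue modulo $R$.

To find $A_2$, fix $\ell$ and let $W\to\infty$. By (\ref{fixed}), the left side of (\ref{affine}) approaches the limit of $|w|^{-2}\det\sum Q_x(w)/\det\Q$ as $w\to0$. Take the gradients of $\chi$ and $w\chi_{\ell+R_+}$ as variables. The limit is then a Schur complement,
\[
\min_\chi\sum_x\Big((1-\rho)\big(\langle|\chi|^2\rangle_x-|\langle\chi\rangle_x|^2\big)+|z(\langle\chi\rangle_x-\chi_x)-1|^2\Big)=\ell-\rho\,(\mathbf b,\Q^{-1}\mathbf b).
\]
Here $\mathbf b$ represents $\sum_x(\langle\chi\rangle_x-\chi_x)$ in the gradient variables, so it equals $b\mathbf 1$ away from the ends. By (\ref{Q}) the minimum is $\ell(1-p(\rho))+O(1)$. Letting $\ell\to\infty$ gives $A_2=1-p(\rho)+o(1)$.

(iii) Let $|w|=\epsilon=1/\ell$ and let $\tau$ be as in (\ref{Z}). Since $\ell\ge W$, (\ref{taylor}) gives $|e_\alpha(\tau,0)|\le e_*(1+C\epsilon)$. On the levels $\alpha=0,2$ use the norm $\sup_n\|(\K_{\alpha\alpha}(0,\tau,0)/e_\alpha)^n\,\cdot\,\|$. On level $1$ use the same norm with $e^{-c}e_0$ in place of $e_\alpha$. By (\ref{powers}) these norms are uniformly equivalent to the original ones. By (\ref{rule}), the norms of the blocks of $\K(w,\tau,0)/e_*$ are bounded by the entries of
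\[
\mathsf A=\begin{pmatrix}1+C\epsilon&C&C\\ C\epsilon&1-c&C\\ C\epsilon^2&C\epsilon&1+C\epsilon\end{pmatrix}.
\]
For a large constant $C_1$, the vector $\mathbf u=(1,C_1\epsilon,\epsilon)$ satisfies $\mathsf A\mathbf u\le(1+C_2\epsilon)\mathbf u$. The components of $\Psi_0$ and $\Psi_1$ are bounded by $C(1,\epsilon,\epsilon^2)$ and $C(\epsilon^2,\epsilon,1)$. Hence $I(w,\tau)/I_a(1)\le C\epsilon$, that is,
\begin{equation}\label{Zbound}
Z(z,w)\le CW\ell\,|w|^2\,|1+w/z|^{2W\rho\ell}.
\end{equation}

For a zero $\lambda$ of $D$ in the disc, the function
\[
w\mapsto\frac{D(\lambda+w)}{wD'(\lambda)}\,(1+w/\lambda)^{-W|\lambda|^2\ell}
\]
is holomorphic for $|w|\le1/\ell$ and equals $1$ at the origin. If $\mathcal N\ge2$, it has a zero with $|w|\le2r$. By Jensen's formula its mean square on $|w|=1/\ell$ is then at least $(2r\ell)^{-2}$. Sum over $\lambda$ and apply Proposition \ref{p:IR} and (\ref{Zbound}). We get $\E\{\mathcal N;\mathcal N\ge2\}\le(2r\ell)^2\,CW\ell r^2$.
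\end{proof}

\section{Factorization of $\det(H-z)$}\label{s:4}
Split the block rows of $H$ into consecutive arcs $Y_1,\dots,Y_K$, $K\ge3$, of lengths $\ell_i$, with $Y_0=Y_K$. Give each arc its own unknown vector $\psi^{(i)}$ with $\ell_i+R$ blocks, and let $\psi_-^{(i)}$, $\psi_+^{(i)}$ be its first and last $R$ blocks. Let $\mathcal D(z,\zeta)$ be the determinant of the system formed by the bulk rows of all arcs and the gluing rows
\[
\psi_+^{(i-1)}-\zeta_i\psi_-^{(i)},\qquad\zeta=\prod_i\zeta_i\neq0 .
\]
Rescaling $\psi^{(i)}$, its bulk rows and the next gluing rows shows that the determinant depends only on $\zeta$. It is a polynomial in $\zeta$, and $\mathcal D(z,1)=\pm\det(H-z)$. Here and below the signs are deterministic and do not depend on $z,\zeta$.

Make each arc into a chain of flux $m$ by adding independent boundary rows, with the same numbers $k_y$ for all arcs. A union of consecutive arcs is made into a chain using the left rows of its first arc and the right rows of its last arc. Write $D(Y)$ for the determinant of the chain $Y$, and set
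\begin{equation}\label{cm}
j_i(z)=\frac{D(Y_{i-1}Y_i)}{D(Y_{i-1})D(Y_i)},\qquad c_m(z)=\pm\prod_{i=1}^KD(Y_i)\,j_i(z).
\end{equation}

\begin{proposition}\label{p:fact}
Fix $\varepsilon,A>0$. Let the chains be admissible at $z$, let $|h-\delta|\le\frac12-\varepsilon$, and let $\ell_i\ge C_1W\log N$ with $C_1$ large enough. Then, with a suitable sign in (\ref{cm}) and with probability at least $1-N^{-A}$,
\begin{equation}\label{ring}
\mathcal D(z,\zeta)=\zeta^{WR_-+m}c_m(z)\big(1+O(N^{-A})\big)\qquad\text{for all }|\zeta|=e^{Lh/(2W\sigma)} .
\end{equation}
If $h=0$, then on the same event, for all $1\le k<k'\le K$,
\begin{equation}\label{open}
D(Y_k\cdots Y_{k'})=\pm\prod_{i=k}^{k'}D(Y_i)\prod_{i=k+1}^{k'}j_i(z)\,\big(1+O(N^{-A})\big).
\end{equation}
\end{proposition}

\begin{proof}
A solution of the bulk equations on $Y_i$ is determined by the values $u_i,v_i$ of its left and right boundary rows. Write
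\[
\psi_-^{(i)}=A_{11}^{(i)}u_i+A_{12}^{(i)}v_i,\qquad\psi_+^{(i)}=A_{21}^{(i)}u_i+A_{22}^{(i)}v_i .
\]
With $\tilde u_i=\zeta_iu_i$, the gluing rows become
\begin{equation}\label{glue}
J_i\binom{v_{i-1}}{\tilde u_i}+\zeta_{i-1}^{-1}A_{21}^{(i-1)}\tilde u_{i-1}-\zeta_iA_{12}^{(i)}v_i,\qquad J_i=\big(A_{22}^{(i-1)},\,-A_{11}^{(i)}\big).
\end{equation}
Thus $\mathcal D$ is $\pm\zeta^{WR_-+m}\prod D(Y_i)$ times the determinant of (\ref{glue}). The same elimination for the chain $Y_{i-1}Y_i$ gives $\det J_i=\pm j_i$.

Choose $|\zeta_i|=e^{\ell_ih/(2W\sigma)}$. We claim that with probability at least $1-N^{-A}$, for all $i$,
\begin{equation}\label{bounds}
|\zeta_i|\,\|A_{12}^{(i)}\|+|\zeta_i|^{-1}\|A_{21}^{(i)}\|\le N^Ce^{-c\ell_i/W},\qquad\|J_i^{-1}\|\le N^C,
\end{equation}
with $c,C$ independent of $C_1$. Given this, the determinant of (\ref{glue}) is $\pm\prod\det J_i\cdot\det(1+E)$, where $E$ has size at most $N$ and $\|E\|\le N^{-A-1}$. This proves (\ref{ring}). The proof of (\ref{open}) is the same, with $\zeta_i=1$ and $u_k=0$, $v_{k'}=0$.

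Let $a$ be a right boundary row on the block $y'$. The corresponding column of $A_{12}$ is $\psi_-^a/(M_a\psi^a)$. The row $M_a$ is independent of $\psi^a$, so $\sqrt W M_a\psi^a/\|\psi^a_{y'}\|$ is a standard Gaussian variable. Proposition \ref{p:chain}(i) with a small fixed $s<0$ gives
\[
t^a_{y'}-t^a_y\ge\frac{\ell_i}{W\sigma}\Big(\delta+\frac12-\frac\varepsilon2\Big)\ge\frac{\ell_i}{W\sigma}\Big(h+\frac\varepsilon2\Big)
\]
for all blocks $y$ at the left end, except with probability $Ce^{-c\ell_i/W}$. This proves the bound on $A_{12}$. The bound on $A_{21}$ follows in the same way from the estimate for left rows.

For $J_i$ we use an elementary fact. Let $M$ be almost surely invertible, and let $M_{kl}$ be Gaussian of variance at least $c/W$ and independent of the other entries. Then $(M^{-1})_{lk}$ is zero or has the form $1/(M_{kl}-x)$ with $x$ independent of $M_{kl}$. Hence
\begin{equation}\label{small}
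\mathbf P\{|(M^{-1})_{lk}|>T\}\le CW/T^2 .
\end{equation}
Let $M$ be the chain $Y_{i-1}Y_i$, numbered so that $Y_i$ starts with row $1$. Suppose that $J_i\binom vu=f$. This gives solutions on the two arcs which satisfy the outer boundary conditions and differ by $f$ on the shared blocks $O_0$. Join them into a vector $\psi$ by taking the left solution on $O_0$. Then $M\psi$ is supported in the block rows $1,\dots,R$. On the event that all entries are at most $N$, its norm is at most $N^C\|f\|$.

For a source in the block row $x$, (\ref{small}) bounds the response by $N^C$ on the blocks $x-R_-,\dots,x+R_+$. The rows $x-1,\dots,1$ then determine the response on the rest of $O_0$. Each of these fewer than $R$ steps inverts one shifted Gaussian block, and costs $N^C$ by (\ref{small}). So both solutions are bounded by $N^C\|f\|$ on $O_0$, and therefore so are $u$ and $v$. A union bound completes the proof of (\ref{bounds}).
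\end{proof}

By Lemma \ref{l:gen}(b), the logarithms of the moduli of both sides of (\ref{ring}) at $\zeta=1$, and of (\ref{open}), have $L^2$ norms at most $N^C$. Here $C$ does not depend on $A$. By the Cauchy--Schwarz inequality, for $h=0$,
\begin{equation}\label{L1}
\text{the logarithms of the moduli of the two sides differ by $O(N^{C-A/2})$ in $L^1$.}
\end{equation}

\section{Proofs of Theorems \ref{t:P}, \ref{t:C}}\label{s:5}
In this section $A$ is a large fixed number.

\medskip
\noindent\textit{Proof of Theorem \ref{t:P}.}
Let $\varphi\ge0$ be smooth with compact support, and put $\varphi_N(z)=\varphi(\sqrt N(z-z_N))$. Its support lies in a disc $B$ of radius $C/\sqrt N=o(1/W)$. Let $m$ be the integer nearest to $\omega(z_N)$. Then $|\delta|\le\frac12-\varepsilon$ on $B$ for some $\varepsilon>0$, and one choice of the $k_y$ is admissible on all of $B$.

Take arcs of lengths between $\ell'$ and $2\ell'$, where $\ell'=\lceil C_1W\log N\rceil$. By (\ref{regime}) there is $\ell$ with $\ell'\ll\ell\ll\sqrt N\ll L$. Combine the arcs into consecutive groups $X_1,X_2,\dots$ of lengths comparable to $\ell$, and put
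\[
F(z)=\prod_kD(X_k)\ {\prod_i}'j_i(z).
\]
The second product is over the cuts between groups. By (\ref{ring}), (\ref{open}) and (\ref{L1}),
\[
\sup_{z\in B}\E\big|\log|\det(H-z)/F(z)|\big|\to0 .
\]
Integrate against $\Delta\varphi_N/(2\pi)$, whose $L^1$ norm does not depend on $N$. We find that $\sum\varphi_N(\lambda_j)$ differs by $o(1)$ in $L^1$ from the sum of $\varphi_N$ over the zeros of $F$ minus the sum over its poles.

By Proposition \ref{p:chain}(ii), the mean number of zeros and poles of $\prod'j_i$ in $B$ is at most
\[
C\,\frac L\ell\cdot\frac{W\ell'}N=C\,\frac{\ell'}\ell\to0 .
\]
So only the polynomials $D(X_k)$ matter, and they are independent. By Proposition \ref{p:chain}(ii), (iii),
\[
\E\exp\Big\{-\sum_{D(X_k)(\lambda)=0}\varphi_N(\lambda)\Big\}
=1-\frac{|X_k|}L\Big(\frac{1-p(\rho)}\pi\int(1-e^{-\varphi})\,d^2z+o(1)+O(\ell^2/N)\Big).
\]
The product over $k$ tends to $\exp\{-\pi^{-1}(1-p(\rho))\int(1-e^{-\varphi})\,d^2z\}$, which is the Laplace functional of the required Poisson process. \hfill$\square$

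\medskip
\noindent\textit{Proof of Theorem \ref{t:C}.}
By reflection of the ring we may assume $b>0$. Write $\nu=\nu_N=m+\frac12$ and $\kappa=\kappa(\rho)$. Let $r_N$ be the radius of the circle $\omega=\nu$, and let $\mathcal A(\varepsilon)=\{z:|\omega(z)-\nu|\le\varepsilon\}$.

Take three arcs of lengths comparable to $L$, with boundary rows of flux $m$ admissible on $\mathcal A(1/4)$. Obtain chains of flux $m+1$ by adding one left row and deleting one right row in each arc. Put $f=c_{m+1}/c_m$. Let $\mathcal Z$ be the set of zeros of the twelve determinants which enter $c_m$ and $c_{m+1}$. By Proposition \ref{p:chain}(ii),
\begin{equation}\label{dens}
\text{the mean density of $\mathcal Z$ in $\mathcal A(1/4)$ is at most $CWL$.}
\end{equation}

\emph{Step 1: two terms suffice.} Fix $z\in\mathcal A(1/4)$. Proposition \ref{p:fact} applies to the flux $m$ with $h=-\frac12$, and to the flux $m+1$ with $h=\frac12$. Write $\zeta^{-WR_--m}\mathcal D=\sum_kd_k\zeta^k$ and $\Theta=e^{L/(4W\sigma)}\ge2$. Cauchy's estimates on $|\zeta|=\Theta^{-1}$ and $|\zeta|=\Theta$ give
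\begin{align*}
|d_k-\delta_{k0}c_m|&\le CN^{-A}\Theta^{k}|c_m|&&(k\le0),\\
|d_k-\delta_{k1}c_{m+1}|&\le CN^{-A}\Theta^{1-k}|c_{m+1}|&&(k\ge1).
\end{align*}
Hence, with probability at least $1-2N^{-A}$, the function $\mathcal R=\mathcal D(\cdot,1)/c_m-1-f$ satisfies
\begin{equation}\label{two}
|\mathcal R(z)|\le CN^{-A}(1+|f(z)|).
\end{equation}

\emph{Step 2: the size of $f$.} For each of our chains, the ratio of the determinants of flux $m+1$ and $m$ is $\pm M_{a'}\psi^a/M_a\psi^a$. Here $a$ is the deleted right row, on a block $y'$, and $a'$ is the added left row, on a block $y$. Both rows are independent of $\psi^a$. So the logarithm of the modulus of the ratio is $\frac12(t^a_y-t^a_{y'})$ plus a term bounded in $L^1$. Put $u(z)=\E\log|f(z)|$. Proposition \ref{p:chain}(i) gives, uniformly on $\mathcal A(1/4)$,
\begin{align}
&\E\big|\log|f(z)|-u(z)\big|\le C\sqrt{L/W},\label{fluct}\\
&u(z)=\frac{L(\omega(z)-\nu)}{2W\sigma}+o(L/W)=-\kappa L\log\frac{|z|}{r_N}+o(L/W).\label{mean}
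\end{align}
The function $u$ is radial, and $|\Delta u|\le CWL$ by (\ref{dens}). As a function of $\log|z|$ it therefore has second derivative $O(WL)$. Take difference quotients in (\ref{mean}) with step $\varepsilon/W$, and let $\varepsilon\to0$ after $N\to\infty$. This yields
\begin{equation}\label{slope}
\frac{du}{d\log|z|}=-\kappa L+o(L).
\end{equation}
In particular, $u$ vanishes on a circle of radius $\tilde r=r_N+o(1/W)$.

\emph{Step 3: the lattice near a ray.} Fix $T>10$ and an angle $\beta$. Put $\eta=(W/L)^{1/4}$ and $z_0=\tilde re^{i\beta}$. Let $B$ be the disc of radius $4\eta/W$ around $z_0$. Let $\Gamma$ be the radial segment of half-length $\eta/W$ centered at $z_0$, and $\Gamma_T$ its $T/L$-neighbourhood. We choose $\varepsilon_N\to0$ so slowly that $B\subset\mathcal A(\varepsilon_N)$.

Let $l(z)=-\kappa L\,\mathrm{Re}(z/z_0-1)$. By (\ref{fluct}) and (\ref{slope}), $\E|\log|f|-l|=o(\eta^{-3})$ on $B$. The Poisson--Jensen formula gives, for $z\in\Gamma_T$,
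\[
\Big|\frac{f'(z)}{f(z)}+\frac{\kappa L}{z_0}\Big|\le\frac{CW}\eta\cdot\frac1{|\partial B|}\int_{\partial B}\big|\log|f|-l\big|+C\sum_{\lambda\in\mathcal Z\cap B}\frac1{|z-\lambda|}.
\]
The first term has mean $o(W\eta^{-4})=o(L)$. By (\ref{dens}), the set $\mathcal Z$ meets $\Gamma_{2T}$ with probability $O(T\eta)$. If it does not, the last sum is at most
\[
2\sum_{\lambda\in\mathcal Z\cap B}\min\{L,\ \mathrm{dist}(\lambda,\Gamma)^{-1}\},
\]
whose mean is $O(L\eta\log\eta^{-1})=o(L)$. So with probability tending to one, $\mathcal Z\cap\Gamma_T=\emptyset$ and $f'/f=-\kappa L/z_0+o(L)$ uniformly on $\Gamma_T$.

Along each half of $\Gamma$, the function $\log|f|$ then changes monotonically by an amount of order $\eta^{-3}$. On the other hand, $\E|\log|f(z_0)||\le C\eta^{-2}$. Hence, with probability tending to one, there is $z_*\in\Gamma$ with $|f(z_*)|=1$, and
\begin{equation}\label{exp}
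f\big(z_*(1+\xi/L)\big)=f(z_*)\,e^{-\kappa\xi+o(1)},\qquad|\xi|\le T .
\end{equation}

Since $z_*$ is random, we need a uniform version of (\ref{two}). Let $\mathcal U$ be the set of $z\in B$ at which (\ref{two}) fails. By Lemma \ref{l:gen}(b),
\[
\E\int_{\mathcal U}(1+\log^+|\mathcal R|)\,d^2z\le N^{C-A/2},
\]
so the integral is at most $N^{-3}$ with probability tending to one. On the disc $|\xi|\le T$ the function $\mathcal R$ is holomorphic and $f$ is bounded. Apply the submean inequality to $\log|\mathcal R|$ on discs of radius $c/L$, which have area at least $cN^{-2}$. It follows that $\mathcal R=o(1)$ uniformly for $|\xi|\le T-1$.

By (\ref{exp}) and Rouch\'e's theorem, the eigenvalues with $|\xi|\le T-2$ are, up to $o(1)$ and with multiplicity, the zeros of $1+f(z_*)e^{-\kappa\xi}$. These form a translate of $(2\pi i/\kappa)\mathbb Z$ along the imaginary axis. All the probability estimates are uniform in $\beta$.

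\emph{Step 4: counting.} Fix a vague neighbourhood of the right side of (\ref{lattice}). Call $\lambda\in\mathcal E_N$ \emph{regular} if the left side of (\ref{lattice}) belongs to it. For large $T$, on the event of Step 3, all eigenvalues with $|\xi|\le T/2$ are regular. There are at least $\kappa T/(2\pi)-2$ of them, and their arguments are within $(T/2+1)/L$ of $\beta$. Integrating over $\beta$, we get with probability tending to one
\[
\frac{T+2}L\,\#\{\text{regular eigenvalues}\}\ge(2\pi-o(1))\Big(\frac{\kappa T}{2\pi}-2\Big).
\]
Since $T$ is arbitrary, the number of regular eigenvalues is at least $(\kappa-o(1))L$ with probability tending to one. Both assertions of the theorem will therefore follow from
\begin{equation}\label{upper}
\limsup\E|\mathcal E_N|/L\le\kappa .
\end{equation}

Fix $0<\varepsilon<1/8$. Let $\varphi\ge0$ be a smooth radial function which equals $1$ on $\mathcal A(\varepsilon)$, vanishes outside $\mathcal A(2\varepsilon)$, is monotone in between, and has $\|\Delta\varphi\|_{L^1}\le CW/\varepsilon$. Proposition \ref{p:fact} applies with $h=0$ on the support of $\Delta\varphi$, with flux $m$ on its outer part and flux $m+1$ on its inner part. By (\ref{L1}),
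\[
\E\sum_j\varphi(\lambda_j)=\frac1{2\pi}\int\Delta\varphi\ \E\log|c_m|\,d^2z+\frac1{2\pi}\int_{|z|<r_N}\Delta\varphi\ u\,d^2z+o(1).
\]
The first term is $O(\varepsilon L)$ by (\ref{dens}). The second equals $\kappa L+o(L)$, by one integration by parts and (\ref{slope}). Letting $\varepsilon\to0$ proves (\ref{upper}). \hfill$\square$

\medskip
The two phases also respond differently to the boundary condition. Twisting the ring by a phase $\zeta$ does not change the approximation $F$ in the first proof. In the second proof it replaces $1+f$ by $1+\zeta f$, so the lattice slides along the circle.

\section{Appendix}
\noindent\textit{Proof of Lemma \ref{l:gen}.}
Let $\mathcal S$ be a nonempty proper set of column blocks, and let $\mathcal X$ be the set of bulk block rows which meet it. Some row of $\mathcal X$ also meets the complement of $\mathcal S$. Hence
\[
W|\mathcal S|=\sum_{y\in\mathcal S}\Big(k_y^*+W\sum_{x\in\mathcal X}\tilde s_{y-x}\Big)\le\sum_{y\in\mathcal S}k_y+W|\mathcal X|-cW .
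\]
So at least $W|\mathcal S|+cW$ rows meet $\mathcal S$. The pairs $(z',[v])$, with $v$ supported on exactly the blocks of $\mathcal S$, form a manifold of complex dimension $W|\mathcal S|$. Even after one row is deleted, a null vector of this kind must satisfy more nondegenerate Gaussian equations than that. The case $k'>k$ of the Kac--Rice theorem gives (a).

By the same inequality and Hall's theorem, the random entries of $M(z)$ contain a perfect matching of rows and columns. Thus $D(z)$ is a polynomial of degree at most one in each of $O(W^2\ell)$ standard Gaussian variables, and it has a coefficient of modulus at least $W^{-CW\ell}$. For a standard Gaussian variable $\xi$ and $(a_0,a_1)\ne0$,
\[
\E\log^2\frac{|a_0+a_1\xi|}{\max(|a_0|,|a_1|)}\le C .
\]
Remove the variables one at a time, always keeping the part which contains this coefficient. This gives $\|\log^-|D|\|_{L^2}\le(W\ell)^C$. Hadamard's inequality bounds $\log^+|D|$. The proof for $H-z$ is the same, with the diagonal as the matching. \hfill$\square$

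\medskip
\noindent\textit{Proof of Lemma \ref{l:gamma}.}
Let $a$ be a boundary row on the last block, let $g$ be the gradient of $t^a$, and take $F=e^{s\sum g_y}$. By the proof of Lemma \ref{l:spec}, for $n\ge C$ the quantity $(\Psi_1,(\K_{00}/e_0)^n\Psi_0)$ is bounded away from zero. Uniformly in $n$, it is within $O(W^{-1/2})$ of an even analytic function of $s/\sqrt W$. So its logarithmic derivative at $s=0$ is $O(1/W)$. Since also $\gamma=O(1/W)$, differentiation of (\ref{null}) gives
\begin{equation}\label{g1}
W\,\E\sum_yg_y=\ell\,W\gamma+O(1)
\end{equation}
uniformly in $\ell\ge C$.

Now fix $\ell$ and let $W\to\infty$. Put $\Phi=\sum\Phi_x$, regarded as a function of $g$, so that $\Phi''(0)=\Q$. Let $\Q^G(g)$ be the matrix of $\sum((1-\rho)C_x+B_x)$ at $w=0$ in the variables $e^{-g_y/2}\chi_{y+1}-\chi_y$. On the subspace $\chi_{\ell+R_+}=0$ this change of variables is unimodular. By (\ref{fixed}), the density of $g$ is proportional to $e^{-W\Phi}a_W$, where
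\[
a_W(g)=e^{\sum(k_y^*-k_y)t_y}\big(\det\Q^G(g)+o(1)\big),
\]
and the error tends to zero together with its derivatives.

Integration by parts gives $W\E\nabla\Phi=\nabla\log a_W(0)+o(1)$. Insert $\nabla\Phi=\Q g+\frac12\Phi'''(0)(g,g)+O(|g|^3)$ and $W\E gg^T=\Q^{-1}+o(1)$. We obtain
\[
W\E g=\Q^{-1}\nabla\Big(\log a_W-\frac12\log\det\Phi''\Big)(0)+o(1).
\]
As $W\to\infty$, the entries of this gradient are bounded independently of $\ell$, because each $g_y$ enters a bounded number of matrix entries. Let a dot denote the derivative at $u=0$ along $g=u\mathbf 1$. By (\ref{Q}) and (\ref{delta}),
\begin{equation}\label{g2}
\sigma W\,\E\sum_yg_y=\ell\delta+\mathrm{Tr}\,\Q^{-1}\big(\dot\Q^G-\tfrac12\dot\Phi''\big)+O(1)+o(1),
\end{equation}
where $O(1)$ does not depend on $\ell$.

For $g=u\mathbf 1$, both matrices are Toeplitz away from the ends. Put $\hat s(v)=\sum s_je^{jv}$. Evaluating the forms on $\chi_y=e^{i\phi y}$ shows that the symbols of $\Q^G$ and $\Phi''$ are $Q^G/|e^{i\phi-u/2}-1|^2$ and $Q^B/|e^{i\phi}-1|^2$, where
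\begin{align*}
Q^G&=(1-\rho)\Big(1-\frac{|\hat s(u/2+i\phi)|^2}{\hat s(u)}\Big)+\rho\Big|\frac{\hat s(u/2+i\phi)}{\hat s(u)}-1\Big|^2,\\
Q^B&=\Big(1-\frac\rho{\hat s(u)}\Big)\Big(1-\frac{|\hat s(u+i\phi)|^2}{\hat s(u)^2}\Big)+\frac\rho{\hat s(u)}\Big|\frac{\hat s(u+i\phi)}{\hat s(u)}-1\Big|^2 .
\end{align*}
With $a_0=\hat s(i\phi)$, $a_1=\hat s'(i\phi)$ and $\hat s'(0)=b$, differentiation gives
\[
\dot Q^G=\tfrac12\dot Q^B=(1-\rho)\big(b|a_0|^2-\mathrm{Re}\,\bar a_0a_1\big)+\rho\,\mathrm{Re}\big((\bar a_0-1)(a_1-2ba_0)\big).
\]
The derivative of $|e^{i\phi-u/2}-1|^2$ at $u=0$ is $-\frac12|e^{i\phi}-1|^2$. Hence $\dot\Q^G-\frac12\dot\Phi''=\frac12\Q$, except for a bounded number of bounded entries near the ends. The trace in (\ref{g2}) is therefore $\ell/2+O(1)$. Comparing with (\ref{g1}), we get
\[
\limsup_{W\to\infty}\big|W\sigma\gamma-\delta-\tfrac12\big|\le C/\ell .
\]
Since $\gamma$ does not depend on $\ell$, the lemma follows. \hfill$\square$

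\begin{thebibliography}{99}
\bibitem{ABK} A. Altland, D. Bagrets, A. Kamenev, Topology vs. Anderson localization: non-perturbative solutions in one dimension, arXiv:1411.5992.
\bibitem{AW} J.-M. Aza\"\i s, M. Wschebor, \emph{Level Sets and Extrema of Random Processes and Fields}, Wiley, 2009.
\bibitem{Dr} R. Drogin, Localization of one-dimensional random band matrices, arXiv preprint, 2025.
\bibitem{FZ} J. Fan, G. Zou, Poisson statistics of one-dimensional random band matrices, arXiv:2609.23389.
\bibitem{Fy} Y. V. Fyodorov, Kac--Rice inspired approach to non-Hermitian random matrices, arXiv:2506.21058.
\bibitem{FM} Y. V. Fyodorov, A. D. Mirlin, Scaling properties of localization in random band matrices: a $\sigma$-model approach, Phys. Rev. Lett. 67 (1991), 2405--2409.
\bibitem{GK} I. Ya. Goldsheid, B. A. Khoruzhenko, Regular spacings of complex eigenvalues in the one-dimensional non-Hermitian Anderson model, Comm. Math. Phys. 238 (2003), 505--524.
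\bibitem{GS} M. Goldstein, W. Schlag, H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions, Ann. of Math. 154 (2001), 155--203.
\bibitem{H1} Y. Han, The circular law for non-Hermitian random band matrices: optimal bandwidth, periodic profile and discrete law, arXiv:2609.01295.
\bibitem{H2} Y. Han, Poisson and Ginibre statistics for non-Hermitian Gaussian block band matrices, arXiv:2612.04018.
\bibitem{HS} Y. Han, Z. Song, A new second-moment method for spectral measures of inhomogeneous non-Hermitian random matrices, arXiv:2611.25547.
\bibitem{HN} N. Hatano, D. R. Nelson, Localization transitions in non-Hermitian quantum mechanics, Phys. Rev. Lett. 77 (1996), 570--573.
\bibitem{HuN} R. Huang, D. R. Nelson, Banded non-Hermitian random matrices, neural networks, and eigenvalue degeneracies, arXiv:2605.19072.
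\bibitem{ML} L. G. Molinari, G. N. Lacagnina, Spectral curves and localization in random non-Hermitian tridiagonal matrices, arXiv:0905.2489.
\bibitem{SS1} M. Shcherbina, T. Shcherbina, Characteristic polynomials of non-Hermitian random band matrices, arXiv preprint, October 2025.
\bibitem{SS2} M. Shcherbina, T. Shcherbina, Characteristic polynomials of non-Hermitian random band matrices near the threshold, arXiv:2604.15355.
\bibitem{YY} H.-T. Yau, J. Yin, Delocalization of one-dimensional random band matrices, arXiv preprint, 2025.
\end{thebibliography}

\end{document}
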